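# The Hassett–Keel program down to 5/9

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every genus and for all α > 5/9 − ε, the log canonical model $\overline M_{g,n}(\alpha)$ is the good moduli space of a smooth open substack of the stack of curves. This was known for α > 2/3 − ε. Every wall in this range is a variation of GIT. For α > 5/9 we describe the curves explicitly and determine the critical values. These include all the values predicted by Alper, Fedorchuk and Smyth, and infinitely many others, which accumulate at 5/9 as the genus grows.

## 1. Introduction

We work over $\mathbb C$. The Hassett–Keel program asks for modular interpretations of

$$\overline M_{g,n}(\alpha)=\operatorname{Proj}\bigoplus_{m\ge0}H^0\big(\overline{\mathcal M}_{g,n},\,m(K_{\overline{\mathcal M}_{g,n}}+\alpha\delta+(1-\alpha)\psi)\big).$$

The *modularity principle* of [AFS1] predicts that this variety is the good moduli space of an open substack of the stack of Gorenstein curves.

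**Previous results.** In arbitrary genus, Hassett and Hyeon crossed the walls 9/11 and 7/10 [HH]. Alper, Fedorchuk, Smyth and van der Wyck crossed the wall 2/3 [AFSW, AFS2]. Fedorchuk and Grimes [FG] presented that wall by GIT for $(g,n)=(2,1)$, and reached 19/29 in that case. For $n=0$ the program is complete in genus at most four [H, HL, ADLW].

In general genus the known range has remained α > 2/3 − ε, and the flip at 19/29 is Problem 5.7 of [AHL]. Tasin and Viviani [TV] identify the Θ-semistable curves for α > 9/11 and restrict their singularities for α ≥ 5/9. Gori, Modin and Pernice [GMP2] construct proper good moduli spaces allowing $A_5$ singularities, but these are not projective for $g\ge3$.

**Setup.** Assume $g\ge1$, and $g\ge5$ if $n=0$. Let α < 11/12 be rational; larger values give $\overline M_{g,n}$. Write $\overline{\mathcal M}=\overline{\mathcal M}_{g,n}$. Let Σ be the divisor of marked points, $L=\omega(\Sigma)$, $d=\deg L$, and $\kappa=\langle L,L\rangle=12\lambda-\delta+\psi$. Then

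$$K_{\overline{\mathcal M}}+\alpha\delta+(1-\alpha)\psi=(2-\alpha)H_t,\qquad H_t=\kappa-t\lambda,\qquad t=\frac{11-12\alpha}{2-\alpha}.$$

The values α = 9/11, 7/10, 2/3, 19/29, 5/9 correspond to $t=1,2,9/4,7/3,3$.

Consider locally planar projective curves of arithmetic genus $g$, possibly nonreduced, with $h^0(\mathcal O)=1$, with $n$ distinct smooth marked points, and with $L$ ample. Their stack has finite type. Indeed, all subcurves have arithmetic genus at most $g$, so $L^{2g+1}$ is very ample [CFHR, Theorem 1.1].

Let $\mathcal U$ be the largest open substack that is smooth and in which the complement of $\overline{\mathcal M}$ has codimension at least two. It contains all the reduced curves. In particular it contains the open substack $\mathcal A$ of *A-curves*, whose singularities are of the types $A_j\colon y^2=x^{j+1}$. Sections of vector bundles on $\mathcal U$ extend from $\overline{\mathcal M}$ to $\mathcal U$. Define

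$$\overline{\mathcal M}_{g,n}(\alpha)=\{X\in\mathcal U:\text{ some section of a positive multiple of }H_t\text{ is nonzero at }X\}.$$

**Theorem A.** *There is $\varepsilon=\varepsilon(g,n)>0$ such that, for every α > 5/9 − ε, the map $\overline{\mathcal M}_{g,n}(\alpha)\to\overline M_{g,n}(\alpha)$ is a good moduli space. If α > 5/9, then $\overline{\mathcal M}_{g,n}(\alpha)\subset\mathcal A$.*

*For each $\alpha_0\ge5/9$ there are a reductive group $G$, an affine $G$-variety $\mathbb H$ and rational characters $\chi_\alpha$ such that $\overline{\mathcal M}_{g,n}(\alpha)=[\mathbb H^{ss}(\chi_\alpha)/G]$ for all α near $\alpha_0$.*

For some small $(g,n)$ the stack and the space both become empty before 5/9.

To describe the curves, put

$$w_{2h}=h^2t-(2h-1)^2,\qquad w_{2h+1}=\tbinom{h+1}{2}t-2h^2 .$$

A component of an A-curve $X$ is *dangling* if its normalization is $\mathbb P^1$ and has exactly one point lying over the singular or marked points. For $x\in X$, set

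- $w(x)=-1$ if $x$ is smooth and unmarked;
- $w(x)=0$ if $x$ is marked;
- $w(x)=w_j+\#\{\text{dangling components through }x\}$ if $x$ has type $A_j$ with $j\ge1$.

A *link of type* $j\ge2$ is an unmarked open subset of $X$ isomorphic to an affine curve $y^2=p(x)$ with $\deg p=j+1$.

**Theorem B.** *Let α > 5/9. An A-curve $X$ lies in $\overline{\mathcal M}_{g,n}(\alpha)$ if and only if both of the following hold.*

1. *Every singular point satisfies $w(x)\ge0$.*
2. *For any disjoint links of types $j_1,\dots,j_r$, the boundary $J$ of their union satisfies $\sum_{x\in J}w(x)\ge\sum_i w_{j_i}$.*

*These conditions are equivalent to Θ-semistability in $\mathcal A$ with respect to $H_t$.*

For example, dangling $A_5$ points appear at 19/29. Below that value, nodally attached genus two tails and tacnodally attached Weierstrass tails disappear.

Call α a *wall* if the stack is not constant near α. Put $\theta=1/(3-t)$, so that $\alpha=(5\theta+2)/(9\theta+1)$.

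**Theorem C.** *At every wall α > 5/9, the number θ lies in one of the sets*

$$W_1=(\mathbb Z_{>0}\setminus\{4\})\cup\{\tfrac12,\tfrac43,\tfrac32,\tfrac92,\tfrac{11}2,\tfrac{13}2,\tfrac{15}2\},\qquad W_2=\{\tfrac75,\tfrac53,\tfrac{17}3,\tfrac{19}3,\tfrac{23}3\}.$$

*Each value in $W_1$ is a wall for every $n$ and all sufficiently large $g$. Each value in $W_2$ is a wall for some $g$, and only when $n=0$. At a wall, the morphism $\overline M_{g,n}(\alpha+\epsilon)\to\overline M_{g,n}(\alpha)$ is not an isomorphism.*

The predictions of [AFS1, Table 3] are θ = 1/2, 1, 4/3, 3/2, 2, 3, 9/2, 6, 8. The additional walls include α = 27/46, 59/101 and 37/64. They also include α = 45/68, which precedes 19/29. At 5/9 and just below it we prove modularity, but we do not give a combinatorial list of the curves.

**Method.** For a curve over a valued field, we extend the height $\kappa-t\lambda$ to all lattices of differentials. The main step (§3) shows that, for $t<3$, a minimizing lattice defines a family of A-curves. Invariant theory and [BCHM] then produce sections realizing the minimum (§4). These sections force the semistable locus of a master space to consist of curves (§§5–6).

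Minimizing heights and proving that the optimizers are special follows the philosophy of [WX, LX]. The tests in §3 are modelled on the stability arguments of Mumford [M] and Gieseker. Producing sections from invariants goes back to [CH].

## 2. Lattices and models

Let $K=\bigcup_N\mathbb C((\pi^{1/N}))$, with valuation ring $R$ and $\log|\pi|=-1$. Each object considered below is defined over some $\mathbb C[[\pi^{1/N}]]$.

Fix $C\in\mathcal M_{g,n}(K)$, with stable model $\mathcal X_0$. An *A-model* is an extension of $C$ to $\mathcal A(R)$. The stable model defines norms on the tautological lines at $C$, and a metric on $L$ over the Berkovich curve $C^{an}$. All of these are written $\|\cdot\|$.

We use the following standard facts [BL, BPR].

- A normal projective model $\mathcal X$ over $R$ has reduced special fibre $X$. The components of $X$ correspond to points $v\in C^{an}$, called *vertices*. The complement of the vertices is the disjoint union of the connected residue classes $\Omega_x$ of the closed points $x\in X$. The ends of $\Omega_x$ correspond to the branches $b$ at $x$. We write $\partial_b$ for the outgoing slope at the corresponding vertex.
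- Let Γ be the skeleton of $\mathcal X_0$, including the rays to Σ. Its complement is a union of open discs. The norm of a regular section of $L^m$ does not increase as one moves into such a disc.
- Let $a$ be the distance to Γ. A generator of $\omega_{\mathcal X}$ at the generic point of $v$ has log norm $a(v)$ at $v$.

### Energy

Let $M\subset H^0(C,L^m)$ be a finitely generated $R$-module without base points on $C$. It defines a function

$$u_M=\tfrac1m\max_{s\in M}\log\|s\|$$

and a normal model, finite over $\mathbb P(M)$. Put $d_v=\frac1m\deg\mathcal O(1)|_v$ and $\mu_u=\sum d_v\delta_v$. Let $m^2E(u)$ be the log norm of a generator of the Deligne pairing $\langle\mathcal O(1),\mathcal O(1)\rangle$. If Δ denotes the sum of outgoing slopes, then

$$\Delta u=\mu_u-\mu_0,\qquad E(u)-E(u')=\int(u-u')\,d(\mu_u+\mu_{u'}). \tag{2.1}$$

Thus $u\ge u'$ implies $E(u)\ge E(u')$. Equality forces $u=u'$, because $u-u'$ then vanishes on the supports of both measures and is harmonic elsewhere.

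Given generators $y_i$ of $M$, the Chow form $\langle\sum\xi_iy_i,\sum\eta_iy_i\rangle$ is a polynomial of bidegree $(md,md)$ in $(\xi,\eta)$. Its log Gauss norm is $m^2E(u_M)$. Its normalized reduction is the Chow form of the special fibre.

### The functional

For a lattice $\Lambda\subset H^0(C,\omega)$ with basis $s_1,\dots,s_g$, set

$$u_\Lambda=\max(0,\log\|s_1\|,\dots,\log\|s_g\|),\qquad \operatorname{vol}\Lambda=\log\|s_1\wedge\dots\wedge s_g\|,$$

$$F_t(\Lambda)=E(u_\Lambda)-t\operatorname{vol}\Lambda .$$

Call Λ *tight* if $F_t(\Lambda')\ge F_t(\Lambda)$ for all lattices $\Lambda'\subset\Lambda$. Call it *saturated* if it contains every $s$ with $\log\|s\|\le u_\Lambda$. A minimizer of $F_t$ has both properties.

We have $u_\Lambda=u_M$ for $M=H^0(\mathcal X_0,L^m)+\operatorname{Sym}^m\Lambda$. Hence $m^2F_t$ is the log norm of a Chow form twisted by $\det^{-tm^2}$, which is a vector in a representation of $GL_g$.

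For a fixed lattice $\Lambda_*$ we also use the penalty

$$\operatorname{pen}(\Lambda)=\min\{c\ge0:\pi^c\Lambda\subset\Lambda_*\}.$$

This is the log norm of $(1,\gamma)$, where γ is the change of basis matrix. By taking tensor products, the following standard lemma applies to $F_t+\eta\operatorname{pen}$ for rational $\eta\ge0$.

**Lemma 2.1.** *Let $W$ be a complex representation of $GL_g$, and let $0\ne\mathbf v\in W_K$.*

1. *If $\gamma\mapsto\log\|\gamma\mathbf v\|$ is bounded below on $GL_g(K)$, it attains its minimum.*
2. *The minimum is attained at γ exactly when the normalized reduction of $\gamma\mathbf v$ is semistable. In that case some homogeneous invariant $I$ of positive degree satisfies $|I(\mathbf v)|=\|\gamma\mathbf v\|^{\deg I}$.*
3. *For a one-parameter subgroup ρ, the function $\log\|\rho(\pi^\epsilon)\mathbf v\|$ is affine for small $\epsilon\ge0$. Its slope is the Hilbert–Mumford weight of the normalized reduction.*

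*Proof.* Part 3 is immediate in a weight basis. Part 2 follows from part 3, the Hilbert–Mumford criterion, and the inequality $|I(\mathbf v)|\le\|\gamma\mathbf v\|^{\deg I}$. In part 1 the vector is semistable over $K$, so GIT semistable reduction [M, Lemma 5.3] applies. ∎

### The model of a lattice

Let $\mathcal X$ be the normal model defined by $u=u_\Lambda$. Let $Z\subset X$ be the common zero locus of $H^0(\mathcal X_0,L^m)$. Then $u>0$ on $\Omega_x$ if $x\in Z$, and $u=0$ on $\Omega_x$ otherwise.

The bundle $L$ extends to an ample line bundle $\mathcal L$ with $\mathcal L^m=\mathcal O(1)$. Off $Z$ it is pulled back from $\mathcal X_0$, and along $Z$ it is generated by Λ. Elements of Λ vanish on Σ as sections of $L$, so no marked point specializes into $Z$.

Call a component, and its branches, *low* if $u(v)=0$ and *high* otherwise. The high components are those contained in $Z$. Put $\sigma_b=\partial_bu$. On a low branch at $x$, the integer $\sigma_b$ is positive if $x\in Z$ and zero otherwise.

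Choose a basis $s_i$ of Λ and rational weights $c_i\ge0$. For a branch $b$ of $v$, plot the points $(\operatorname{ord}_b s_i,c_i)$ for the sections with $s_i|_v\neq0$. If $v$ is low, also plot $(\sigma_b,0)$. Let $c_v$ be the least second coordinate. Let $f_b$ be the greatest convex nonincreasing function on $[0,\infty)$ lying below the plotted points. Put

$$e_v=2d_vc_v+2\sum_b\int_0^\infty(f_b-c_v).$$

Mumford's formula for the Chow weight [M, Theorem 2.9], with multiplicities computed by Newton polygons, gives for small $\epsilon>0$

$$F_t(\langle\pi^{\epsilon c_i}s_i\rangle)-F_t(\Lambda)=\epsilon\Big(t\sum c_i-\sum e_v\Big). \tag{2.2}$$

For a tight lattice, therefore, $\sum e_v\le t\sum c_i$.

To *test with a subspace* $U\subset\overline\Lambda=\Lambda\otimes_R\mathbb C$ means to use an adapted basis, with weight 0 on $U$ and weight 1 on the other basis vectors. A high component on which $U$ vanishes then contributes $2d_v$. On the other components, a high branch contributes $\operatorname{ord}_bU$ and a low branch contributes $\min(\operatorname{ord}_bU,\sigma_b)$. **For a tight lattice, the total is at most $t\operatorname{codim}U$.**

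## 3. Tight lattices give A-models

**Theorem 3.1.** *If $0<t<3$ and Λ is tight, then $\mathcal X$ is an A-model and $\mathcal L=\omega_{\mathcal X}(\Sigma)$.*

Put $D=u-a$. At the generic point of $v$ we have $\mathcal L=\pi^{-D(v)}\omega_{\mathcal X}$. The main task is to show that $D$ vanishes at all vertices.

Let $x\in Z$, and let $s\in\Lambda$ generate $\mathcal L$ at $x$. On a branch $b$ of $v$ at $x$, the reduction of $\pi^{D(v)}s$ has a pole of order $n_b=1+\partial_bD$. Moreover

$$\sum_{b\text{ at }x} n_b=2\delta_x. \tag{3.1}$$

To see this, suppose there are $r$ branches. Semistable reduction replaces $x$ by a curve of genus $h=\delta_x-r+1$. Since $s$ has no zeros or poles on $\Omega_x$, counting degrees gives $\sum(n_b-1)=2h-2+r$.

Let $m_b$ be the multiplicity of $b$. Test with the sections vanishing at $x$. They do not all vanish on a high component, since Λ generates the ample bundle $\mathcal L$ there. We obtain

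$$\sum_{b\text{ high}}m_b+\sum_{b\text{ low}}\min(m_b,\sigma_b)\le2. \tag{3.2}$$

So $x$ has at most two branches. If it has two, each is either smooth or low with $\sigma_b=1$.

### Step 1. The maximum of D

Consider the union of the components of $X$ on which $D$ is maximal. *No connected component $Y$ of this union lies in $Z$.*

Suppose $Y\subset Z$. Near $Y$, multiplication by $\pi^{\max D}$ maps $\mathcal L$ to $\omega_{\mathcal X}$. This induces an injection $\mathcal L|_Y\hookrightarrow\omega_Y$. Let $B$ be a general divisor of the globally generated bundle $\mathcal L|_Y$, of degree $d_Y$. Duality gives

$$h^0(\mathcal L|_Y)=d_Y+1-\operatorname{rank}\big(H^0(\omega_Y)\to\omega_Y|_B\big).$$

By the injection, this rank is at least $h^0(\mathcal L|_Y)-1$. Hence $r=\dim\overline\Lambda|_Y$ satisfies Clifford's inequality $d_Y\ge2r-2$. Also $r\ge2$.

Test with the sections vanishing on $Y$. If $Y=X$, then $n=0$ and $4g-4<3g$, which is false. Otherwise another component meets $Y$ at a point $x$ and contributes at least 1. Thus $2d_Y+1<3r$, which forces $r=d_Y=2$.

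Now test with the sections vanishing at $x$. They restrict to the multiples of a single section on $Y$, so $Y$ contributes at least 2. The other component contributes at least 1. This contradicts $t<3$.

It follows that $D\le0$ at every vertex. In particular, all vertices on Γ are low.

### Step 2. Vertices off the skeleton

Call a vertex $T\notin\Gamma$ a *top* if no vertex lies strictly between $T$ and Γ. Its normalization is $\mathbb P^1$. Let $b$ be its branch pointing towards Γ, at a point $x$.

By (2.1), $\sigma_b$ is the total degree of the vertices in the closed disc bounded by $T$. Thus $\sigma_b\ge d_T\ge1$ and $n_b=\sigma_b+2$. The function $u$ is positive on the segment from $T$ to Γ, except possibly at $T$. Hence $x\in Z$ and $\Omega_x$ meets Γ.

Suppose that $x$ has a second branch $b'$, on a vertex $v$. There are two possibilities.

- The vertex $v$ lies on Γ. Then $n_{b'}=\sigma_{b'}+1\ge2$.
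- The vertex $v$ is another top. Then $n_{b'}=\sigma_{b'}+2$. Also $\Gamma\subset\Omega_x$, so $n=0$ and $\delta_x=g+1$.

*The branch $b'$ is smooth.* Suppose it is not. Then $v$ is low and $\sigma_{b'}=1$. In the first case $n_{b'}=2$, and (3.1) gives $n_b\ge4$. In the second case $n_{b'}=3$ and $n_b=2g-1$. In both cases $n_b>n_{b'}$ and $\sigma_b\ge2$, so $b$ is smooth.

Take a semistable model $\mathcal Y$ whose skeleton is Γ together with the segment from Γ to $v$. Arrange that $v$ is a smooth component, and that the retraction $p$ of $T$ to this skeleton is a vertex. Then $p\ne v$ and $a(p)\le a(v)$.

Let $q$ be a section through a general point of $v$. For $N>0$ we have $H^1(\omega(Nq))=0$ on the special fibre. So any nonzero form on $v$ with poles only at $q$, extended by zero, lifts to some $\xi\in H^0(\omega_{\mathcal Y}(Nq))$. The form $\pi^{a(v)}\xi$ has norm 1 at $v$. It has norm less than 1 at $p$, and hence at $T$. It is therefore a local section of $\mathcal L$ at $x$ that vanishes on $b$.

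Divide these sections by $s$. We find that the ideal of $b$ in $\widehat{\mathcal O}_{X,x}$ contains all functions of order at least $n_{b'}$ on the normalization of $b'$. Since $b$ is smooth, $\delta_x\le n_{b'}$. This contradicts (3.1).

*The point $x$ has type $A_{2i-1}$, and $D(T)=D(v)$.* If $D(v)>D(T)$, then $\pi^{D(v)}s$ reduces to a section of $\omega_X$ supported on the smooth branch $b'$. Such a section has no pole, whereas $n_{b'}\ge2$. So $D(T)\ge D(v)$.

If $v\in\Gamma$, this gives $D(T)=0$. Then $T$ is high, so $b$ is smooth. If $v$ is a top, symmetry shows that $b$ is smooth and $D(T)=D(v)$. In either case $x$ has type $A_{2i-1}$ for some $i$, and $n_b=n_{b'}=i$.

Suppose now that $v$ is low and $d_T<\sigma_b$. Then $T$ is high and meets another component in its disc. Test with the sections vanishing on $T$. They have codimension at most $d_T+1$, and they vanish on $b'$ to order at least $i>\sigma_{b'}$. Therefore

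$$2d_T+\sigma_{b'}+1<3(d_T+1). \tag{3.3}$$

If $v\in\Gamma$, then $\sigma_{b'}=\sigma_b+1\ge d_T+2$, contradicting (3.3). So when $v\in\Gamma$, we have $D(T)=0$ and $T$ is the only vertex in its disc.

### Step 3. Every top meets a vertex of Γ

If the point $x$ has no branch on a vertex of Γ, then $n=0$ and $g\ge5$.

Suppose $x$ is unibranch. The function $D$ strictly decreases away from Γ, so its maximum over the vertices is attained only at $T$. By Step 1, $T$ is low. We have $\sigma_b=2g-2$, so (3.2) shows that $x$ has type $A_{2g}$. Choose a basis adapted to the order of vanishing at $b$, and put $c_i=(6-\operatorname{ord}_bs_i)_+$. The orders below 6 are even, so $\sum c_i\le12$. But $e_T\ge36$, contradicting (2.2).

Suppose $x$ joins two tops $T$ and $v$. Then $x$ has type $A_{2g+1}$, and $\sigma_b=\sigma_{b'}=g-1\ge4$. By Step 1 we may assume that $v$ is low. Inequality (3.3) then excludes $d_T\le2$.

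Orders below 3 agree on the two branches. Take an adapted basis and put $c_i=(3-\operatorname{ord}_bs_i)_+$, so that $\sum c_i\le6$. Then

$$e_v\ge9,\qquad e_T\ge2d_Tc_T+(3-c_T)^2\ge9.$$

This again contradicts (2.2).

### Step 4. The singularities

Now $D=0$ at all vertices. By normality $\mathcal L=\omega_{\mathcal X}(\Sigma)$, and all low vertices lie on Γ.

If $x\notin Z$, then $u=0$ on $\Omega_x$. By (2.1), $\Omega_x$ contains no vertex of the stable model. Its boundary lies in Γ. So it is an unmarked annulus, or a disc with at most one marked point. Hence $x$ is a node or a smooth point, and the marked points remain smooth and distinct.

If $x\in Z$, then $X$ is Gorenstein at $x$. Adjunction gives $n_b=2\delta_b+i_b$, where $\delta_b$ is the delta invariant of $b$ and $i_b$ is the length of its intersection with the residual curve. Since $\delta_b\ge m_b-1$, a low branch satisfies

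$$\sigma_b=n_b-1\ge m_b,\quad\text{unless $x$ is an ordinary cusp.} \tag{3.4}$$

By (3.2), $x$ has multiplicity at most two. This proves Theorem 3.1. ∎

## 4. Sections realizing the minimum

For $\mathcal X\in\mathcal U(R)$ extending $C$, let $u_{\mathcal X}$ be the function defined by $H^0(\mathcal X,L^m)$. The log norm of a generator of $H_t$ at $\mathcal X$ is

$$h_t(\mathcal X)=E(u_{\mathcal X})-t\operatorname{vol}H^0(\omega_{\mathcal X}).$$

For $f\in H^0(NH_t)$ we therefore have

$$\tfrac1N\log\|f(C)\|\le h_t(\mathcal X),\quad\text{with equality exactly when }f(X)\neq0. \tag{4.1}$$

For an A-model, $a\ge0$ gives $H^0(\mathcal X_0,L^m)\subset H^0(\mathcal X,L^m)$, and so $u_{\mathcal X}\ge0$.

Put $\nu_t(C)=\inf_\Lambda F_t(\Lambda)$. On the universal curve $\overline{\mathcal M}_{g,n+1}$, where $L=\psi_{n+1}$, put

$$\mathcal D=L+(2-\alpha)H_t.$$

Here $H_t$, and κ below, are pulled back from $\overline{\mathcal M}$.

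**Proposition 4.1.** *Let $0<t\le3$.*

1. *The number $\nu_t(C)$ is the infimum of $h_t$ over A-models. In particular, $\frac1N\log\|f(C)\|\le\nu_t(C)$ for all $f\in H^0(NH_t)$.*
2. *Let $m$ be sufficiently divisible, depending only on $g,n,t$. For all $C$ and all $p\in C(K)$, there are $f\in H^0(mH_t)$ and $\beta\in H^0(m\mathcal D)$ with*
$$\tfrac1m\log\|f(C)\|\ge\nu_t(C),\qquad \tfrac1m\log\|\beta(p)\|\ge(2-\alpha)\nu_t(C).$$

*Proof.* (1) For an A-model, $h_t(\mathcal X)\ge F_t(H^0(\omega_{\mathcal X}))$ by monotonicity of $E$.

Conversely, let $t<3$ and fix $\Lambda_*$. The function $F_t+tg\operatorname{pen}$ is bounded below, since $E\ge0$. A minimizer is tight, since pen is monotone. Theorem 3.1 gives an A-model with $h_t(\mathcal X)\le F_t(\Lambda_*)$. The case $t=3$ follows by taking a limit, because $h_3\le h_t$ on A-models.

(2) We may assume $\nu_t(C)>-\infty$. We first construct sections of nearby divisors.

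The class κ is ample on $\overline M_{g,n}$, and $L$ is nef and relatively ample. So $L+\epsilon\kappa$ is ample for every rational $\epsilon>0$. Choose a divisible $r$ such that $B=H^0(r(L+\epsilon\kappa))$ has no base points.

A basis of $H^0(\omega)$ and a local generator of κ give a Chow form on $B\oplus\operatorname{Sym}^r\mathbb C^g$. Its twist by $\det^{-tr^2}$ has log norm $r^2F_t$. By Lemma 2.1, some $GL_g$-invariant $I$, of degree $N$ say, takes a value of log norm $Nr^2\nu_t(C)$.

Evaluating $I$ in local frames defines a section of a line bundle on all of $\overline{\mathcal M}$. To identify the bundle, use invariance under scalars. Each monomial of $I$ has total degree $Nrtg$ in $\operatorname{Sym}^r\mathbb C^g$, and hence degree $Nr(2d-tg)$ in $B$. In particular $2d\ge tg$, and the line bundle is

$$Nr^2\big(H_t+(2d-tg)\epsilon\kappa\big).$$

Some element of $B$ has norm one at $p$. Taking products, we obtain both asserted inequalities for multiples of $H_t+\epsilon'\kappa$ and $\mathcal D+\epsilon'\kappa$, with $\epsilon'\ge0$ arbitrarily small. In particular $H_t$ and $\mathcal D$ are pseudoeffective.

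It remains to remove $\epsilon'$. The standard pullback formulas give

$$\mathcal D=K_{\overline{\mathcal M}_{g,n+1}}+\alpha\delta+(1-\alpha)\sum_{i\le n}\psi_i.$$

If $n>0$, the last term is nef and big. On the coarse space, $\mathcal D$ is then $\mathbb Q$-linearly equivalent to the log canonical divisor of a klt pair with big boundary. If $n=0$, it is a klt log canonical divisor and is itself big. Indeed, $H_{4-4/g}$ is effective by [CH], and $t\le3<4-4/g$.

In either case, [BCHM, Theorem 1.2] and the basepoint-free theorem give a minimal model on which $\mathcal D$ is semiample. On a resolution, its pullback is therefore $\mathcal P+\mathcal N$, where $\mathcal P$ is semiample and $\mathcal N$ is the negative part of Nakayama's σ-decomposition.

The coefficients of the negative part are lower semicontinuous on the pseudoeffective cone [N, III.1.7]. So every effective $\mathbb Q$-divisor equivalent to $\mathcal D+\epsilon'\kappa$ pulls back to a divisor containing $(1-o(1))\mathcal N$.

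Lift $p$ to an $R$-point of the resolution. The sections already constructed show that

$$-\operatorname{ord}_p\mathcal N\ge(2-\alpha)\nu_t(C).$$

Any sufficiently divisible $m$ for which $m\mathcal P$ has no base points now supplies β. The same argument applied to $(2-\alpha)H_t$ supplies $f$. ∎

## 5. The master space

Fix $0<t\le3$ and a large $m$ as in Proposition 4.1. Let $V_1$ and $V_m$ be the bundles on $\mathcal U$ with fibres $H^0(\omega)$ and $H^0(L^m)$. Grothendieck–Riemann–Roch gives, as $\mathbb Q$-line bundles,

$$\det V_m=\lambda+\tbinom m2\kappa. \tag{5.1}$$

Let $P\to\mathcal U$ be the bundle of frames of $V_1$, $V_m$ and κ. Its structure group is $G=GL_g\times GL_{\operatorname{rk}V_m}\times\mathbb G_m$, and $H_t$ corresponds to a rational character $\chi_\alpha$.

The space $P$ is affine over a locally closed subscheme of a pointed Hilbert scheme. The Plücker bundles are combinations of λ and κ, and $L$ is trivial along Σ. So $\mathcal O_P$ is ample, and $P$ is an irreducible quasi-affine variety.

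Consequently, any finite subset of $\mathcal O(P)$ lies in the coordinate ring of an affine $G$-variety $\mathbb H$ containing $P$ as a dense open subset. We choose $\mathbb H$ so that the coefficients of the following tensors are regular on it:

- **(a)** the multiplication $\operatorname{Sym}^mV_1\to V_m$;
- **(b)** the Chow form of the frame of $V_m$;
- **(c)** an isomorphism realizing a multiple of (5.1), and its inverse;
- **(d)** all $\beta\in H^0(m\mathcal D)$, viewed as sections of $V_m\otimes H_t^{m(2-\alpha)}$, and generators of the section ring of a multiple of $H_t$.

That ring is finitely generated by [BCHM].

An *arc* will mean a point $z\in\mathbb H(R)$ whose generic point is a framed smooth curve $C$. The frames span lattices $\Lambda_1\subset H^0(\omega)$ and $\Lambda_m\subset H^0(L^m)$. Let $\ell=\operatorname{vol}\Lambda_1$, let $k$ be the log norm of the frame of κ, and let $u$ be the function defined by the module $\Lambda_m$. Conditions (a)–(c) give

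$$u\ge\max_{s\in\Lambda_1}\log\|s\|,\qquad E(u)\le k,\qquad \operatorname{vol}\Lambda_m=\ell+\tbinom m2k. \tag{5.2}$$

**Lemma 5.1.** *Suppose $u\ge0$. Then $F_t(\Lambda_1)\le k-t\ell$, and equality forces $u=u_{\Lambda_1}$ and $k=E(u)$.*

*Suppose that equality holds and that $\Lambda_1$ is saturated. Let $\mathcal W\in\mathcal U(R)$ extend $C$, with $u_{\mathcal W}=u$ and $\Lambda_m\subset H^0(\mathcal W,L^m)$. Then $z$ is a point of $P(R)$ lying over $\mathcal W$.*

*Proof.* The first statement follows from (5.2) and the strict monotonicity of $E$. For the second, saturation gives $H^0(\omega_{\mathcal W})\subset\Lambda_1$. Therefore

$$\operatorname{vol}\Lambda_m\le\operatorname{vol}H^0(\mathcal W,L^m)=\operatorname{vol}H^0(\omega_{\mathcal W})+\tbinom m2k\le\operatorname{vol}\Lambda_m.$$

Both inclusions of lattices are thus equalities, and all three frames extend over $\mathcal W$. The resulting point of $P(R)$ equals $z$, because $\mathbb H$ is separated. ∎

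If $\mathcal W$ is normal, the inclusion $\Lambda_m\subset H^0(\mathcal W,L^m)$ already follows from $u_{\mathcal W}=u$.

**Proposition 5.2.** *We have $\mathbb H^{ss}(\chi_\alpha)\subset P$. If $t<3$, this locus consists of framed A-curves.*

*Proof.* Choose an arc through a given semistable point. Some $f\in H^0(NH_t)$ is a unit on the arc. By Proposition 4.1(1),

$$k-t\ell=\tfrac1N\log\|f(C)\|\le\nu_t(C).$$

For $p\in C(K)$, choose β as in Proposition 4.1(2). Condition (d) gives

$$(2-\alpha)\nu_t(C)\le\tfrac1m\log\|\beta(p)\|\le u(p)+(2-\alpha)(k-t\ell).$$

Thus $u(p)\ge0$. Since $C(K)$ is dense in $C^{an}$, we have $u\ge0$. By Lemma 5.1,

$$\Lambda_1\text{ minimizes }F_t,\qquad u=u_{\Lambda_1},\qquad k=E(u). \tag{5.3}$$

If $t<3$, apply Lemma 5.1 to the A-model given by Theorem 3.1. If $t=3$, apply it to the model constructed in §6. ∎

**Proof of Theorem A.** If $H_t$ is not pseudoeffective, everything is empty near $t$. Otherwise a multiple of $H_t$ has sections, by [BCHM] as in §4.

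For a homogeneous section $f$ of positive degree, Proposition 5.2 shows that $P_f=\mathbb H_f$, which is affine. So $\mathcal U_f=[P_f/G]$ has good moduli space $\operatorname{Spec}\Gamma(\mathcal U_f,\mathcal O)$. This is the chart $\{f\ne0\}$ of $\overline M_{g,n}(\alpha)$. The good moduli space assertion follows for α ≥ 5/9.

Now enlarge $\mathcal O(\mathbb H)$ by a nonzero section of a multiple of κ. Also add a nonzero section of a multiple of $H_{t_1}$ for some $t_1>t$, if one exists. For $t'$ near $t$, variation of GIT gives

$$\mathbb H^{ss}(\chi_{\alpha'})\subset\mathbb H^{ss}(\chi_\alpha)\subset P.$$

By our choices, the first set is empty only if no multiple of $H_{t'}$ has sections. When it is nonempty, there are inclusions of spaces of semi-invariants

$$\mathcal O(\mathbb H)_{N\chi_{\alpha'}}\subset H^0(NH_{t'})\subset\mathcal O\big(\mathbb H^{ss}(\chi_{\alpha'})\big)_{N\chi_{\alpha'}}.$$

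The outer spaces agree for large divisible $N$. Hence the GIT quotient is $\overline M_{g,n}(\alpha')$, and the quotient stack is $\overline{\mathcal M}_{g,n}(\alpha')$. Taking $t=3$ also covers an interval below 5/9. ∎

## 6. The wall 5/9

Let $t=3$. We require two further sets of functions to be regular on $\mathbb H$.

- **(e)** For $y_0,y_1\in V_m$, the Wronskian $y_0^2\,d(y_1/y_0)$ is a section of $L^{2m+1}$. Take the coefficients of the Chow form of the system spanned by the $(2m+1)$-st powers of the frame of $V_m$ and the $m$-th powers of its Wronskians.
- **(f)** For $y_0,y_1,y_2\in V_m$, $s\in V_1$ and $0\le j<md$, consider the total residue of $(y_0/y_1)(y_2/y_0)^js$ along $y_1=0$. It is regular wherever $\langle y_0,y_1\rangle\ne0$. Multiply it by a power of $\langle y_0,y_1\rangle$ to obtain a polynomial, and take the coefficients.

Consider an arc satisfying (5.3), and let $(\mathcal X,\mathcal L)$ be the model of $\Lambda_1$. We construct the model $\mathcal W$ required in Lemma 5.1.

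### The discrepancies

Condition (e), the equality $k=E(u)$, and strict monotonicity show that the Wronskians are regular sections of $\mathcal L^{2m+1}$. For general complex linear combinations $y_0,y_1$ of the frame, $d(y_1/y_0)$ generates $\omega_{\mathcal X}$ at each generic point of $X$. Thus $D\ge0$ at every vertex.

In particular, the low vertices lie on Γ. As in Step 4 of §3, $X$ is nodal off $Z$ and its marked points are smooth and distinct.

Let $Y\subset Z$ be the union of the components with $D>0$. Testing with $U=0$ shows that $Z\ne X$, since otherwise $n=0$ and $4g-4\le3g$.

Let $B$ be a component of the image of $Y$ in $\mathbb P(\Lambda_m)$. The components of $Y$ over $B$ meet some other component of $X$. Test with the sections vanishing at such a meeting point. Since $\operatorname{Sym}^m\Lambda_1\subset\Lambda_m$, ratios of elements of $\Lambda_1$ are pulled back from $B$. So the components of $Y$ over $B$ contribute at least their total degree over $B$. The other component contributes at least 1. That degree is therefore at most two.

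### A Gorenstein model

Work over a discrete valuation ring of definition. Put $\xi=y_1/y_0$ and $\eta=y_2/y_0$, with the $y_i$ general. Let $O$ be the completed local ring of the ξ-line at the generic point of its special fibre.

Since $k=E(u)$, the symbol $\langle y_0,y_1-\zeta y_0\rangle$ is a unit for $\zeta\in\mathbb C$. Apply (f) to $y_1-\zeta y_0$ for general ζ. It gives

$$\operatorname{Tr}(\phi\,s/d\xi)\in O\qquad\text{for all }\phi\in O[\eta],\ s\in\Lambda_1 .$$

The local factor of $O[\eta]$ corresponding to $B$ contains the unramified extension $O_B$ with residue field $\mathbb C(B)$. Let $\widetilde O$ be the product of the completed local rings of $\mathcal X$ at the components of $Y$ over $B$. It is étale of degree at most two over $O_B$. Components with $D=0$ contribute integrally to the trace. Hence

$$\operatorname{Tr}_{\widetilde O/O_B}(\phi\,s/d\xi)\in O_B .$$

Choose $s$ generating $\mathcal L$ at these components. Degree one would contradict $D>0$. So $\widetilde O=O_B\oplus O_B\iota$, where $\iota^2$ is a unit of $O_B$.

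Taking $\phi=1$ shows that $D$ is constant over $B$ and that

$$s/d\xi=c+c'\pi^{-D}\iota,\qquad c\in O_B,\quad c'\in O_B^\times.$$

Thus $s$ generates the dualizing module of the order $O'=O_B[\pi^D\iota]$. Taking $\phi=\eta$ shows that $\eta\in O'$. The ring $O'$ does not depend on the general $y_2$, so $\Lambda_m/y_0\subset O'$.

Replace each $\widetilde O$ by $O'$. This defines a reflexive subalgebra of $\xi_*\mathcal O_{\mathcal X}$, and hence a Cohen–Macaulay model $\mathcal W$ with finite maps

$$\mathcal X\to\mathcal W\to\mathbb P(\Lambda_m).$$

Off the image of $Y$ we have $\mathcal W=\mathcal X$ and $\omega_{\mathcal W}(\Sigma)=\mathcal L$. At a point in the image of $Y$, choose $s\in\Lambda_1$ such that $s^m$ generates $\mathcal O(1)$. Then $s$ generates $\omega_{\mathcal W}$ in codimension one, and hence everywhere nearby.

So $\mathcal W$ is Gorenstein and $\omega_{\mathcal W}(\Sigma)^m=\mathcal O(1)$. It remains to show that its special fibre $W$ lies in $\mathcal U$.

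### The special fibre

Let $x\in W$ lie in the image of $Z$. All its preimages lie in $Z$. Indeed, if there are several, connectedness of a Cohen–Macaulay ring in codimension one puts each of them on $Y$.

The multiplicity of $W$ at $x$ is $\sum_b\operatorname{ord}_b\mathfrak m_x$, summed over the branches of $X$ above $x$. Inequality (3.4) holds for the low branches of the Gorenstein curve $W$, by the same adjunction formula. Testing with the sections vanishing at $x$ therefore bounds the multiplicity by three. A Gorenstein curve singularity of multiplicity at most three is planar, since its Artinian reduction is curvilinear.

The nonreduced components of $W$ are double. By the multiplicity bound, their supports are smooth and disjoint. Now let $B$ denote one of these supports. Let $d_B$ be its degree, and let $j$ be the length of its intersection with the other components.

Test with the sections vanishing on $B$, of codimension $r\le d_B+1$. The components over $B$ contribute $4d_B$. Any other component $v$ contributes at least its intersection number $j_v$ with $B$. For a low branch this uses $\sigma_b\ge2(b\cdot B)-1$. For a high component on which the sections vanish it uses $d_v\ge\max(1,2j_v-2)$. Thus

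$$4d_B+j\le3r.$$

This forces $r=d_B+1$, so $B\cong\mathbb P^1$ and $j\le2$.

Let $-\nu$ be the degree of the conormal bundle of $B$ in $W$. The local equations $y^2h=0$ give three facts:

- $d_B=\nu+j-2$;
- the nilradical along $B$ has degree $-\nu-j<0$;
- $T^1_W|_B$ has degree $2\nu+j=2d_B+4-j>0$.

Hence $h^0(\mathcal O_W)=1$ and $H^1(T^1_W)=0$, so $W$ is unobstructed.

Near a general point of $B$, write the versal family as $y^2=\phi$. The values of φ at two general points of $B$ have independent differentials on the base, since $H^0(T^1_W)$ separates those points. So the nonreduced locus has codimension at least two. Among reduced planar curves, the non-nodal locus also has codimension at least two. Therefore $W\in\mathcal U$. This completes the proofs of Proposition 5.2 and Theorem A. ∎

## 7. Proof of Theorem B

Let $0<t<3$. A *test configuration* for $X$ is a $\mathbb G_m$-equivariant family of A-curves over $\mathbb A^1$ with fibre $X$ over 1. Its *weight* is the degree of $H_t$ on the natural compactification over $\mathbb P^1$. Θ-semistability means that all weights are nonnegative.

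A section of $NH_t$ that is nonzero at $X$ vanishes at the origin to order $N$ times the weight. So all curves in $\overline{\mathcal M}_{g,n}(\alpha)$ are Θ-semistable.

### Weights of degenerations

A *diagram* in $X$ is a collection of disjoint links, possibly empty, together with a set $J$. This set consists of their boundary points and possibly further singular points outside the links. The weight of the diagram is $\sum_Jw(x)-\sum w_{j_i}$. Conditions (1) and (2) of Theorem B say that all diagrams have nonnegative weight.

The next lemma shows that these conditions are equivalent to Θ-semistability. For related analyses of degenerations, see [AFSW, GMP1, TV].

**Lemma 7.1.** *The weight of each diagram is the weight of a test configuration. The weight of each test configuration is at least a nonnegative linear combination of weights of diagrams.*

*Proof.* On the central fibre, the moving components are rational. At an isolated fixed point $x$ other than a node, all branches have the same speed $c_x$. They are either all attracting or all repelling. The weight is

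$$\sum_{x\text{ repelling}}c_xw_{j(x)}-\sum_{x\text{ attracting}}c_xw_{j(x)}, \tag{7.1}$$

where $j=0$ at unmarked smooth points and $j=1$ at marked points.

This is the character computation of [AFS1]. By localization, a branch contributes $\pm c_x(n_b-1)^2$ to κ, where $n_b$ is the pole order of a generator of $L$. The contribution to λ of an $A_{2h}$ or $A_{2h+1}$ point comes from the forms $x^i\,dx/y$ with $0\le i<h$.

*From a diagram to a degeneration.* A type 3 link together with an unmarked smooth boundary point is a type 2 link, and $w_3+1=w_2$. Make this replacement first.

Normalize $X$ at $J$. Degenerate each link to $y^2=x^{j+1}$, with speed one. On the rest of the curve, take the deformation to the normal cone at the preimages of $J$. For a dangling component through $J$, keep only the exceptional line. Reglue at each $x\in J$ using the Rees algebra of $\mathcal O_{X,x}$, filtered by order of vanishing on the normalization. This preserves the type of $x$.

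The result has $L$ nef. Its components of degree zero are rational bridges, which we contract. By (7.1), its weight is that of the diagram.

*From a degeneration to diagrams.* Near a non-nodal isolated fixed point, write the family in equivariant Weierstrass form $y^2=p(x,\pi)$.

If the point is repelling, homogeneity forces $p=x^{j+1}$. Exactly one point of $X$ flows to it, and that point has the same type. If the point is attracting and singular, its basin is the open affine family given by that equation. The basin meets $X$ in a link. Give these points and links of $X$ the speeds of their limits.

Let $z$ be a boundary point of a link of speed $c$. The orbits of nearby points of the link converge to the orbit of $z$, followed by a chain of moving components. Consecutive components of this chain meet at nodes that are smoothed in the family. The equations $xy=\pi^r$ show that speeds decrease along the chain.

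So $z$ is a node, a marked point, or one of the points just described, with speed at least $c$. If $z$ is smooth and unmarked, ampleness forces the chain to have length one, and $z$ has speed $c$. Conversely, by ampleness, every repelling unmarked smooth point arises in this way.

Finally, consider a dangling component of $X$ through a point with repelling limit. Comparing degrees shows that it specializes to a dangling component. The latter contains an attracting unmarked smooth point of the same speed.

For $c>0$, form the diagram consisting of the links and singular points of speed greater than $c$, together with the boundary points of those links. By the preceding paragraphs, (7.1) is at least the integral over $c$ of the weights of these diagrams. ∎

### Sufficiency

Suppose $X$ satisfies (1) and (2). Choose a smoothing $\mathcal X$ with generic fibre $C$, and put $\Lambda_*=H^0(\omega_{\mathcal X})$. By (4.1) and Proposition 4.1(2), it suffices to prove $h_t(\mathcal X)=\nu_t(C)$.

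*The model of $\Lambda_*$ is $\mathcal X$.* For $g\ge5$ we have $w_{2g}+1<0$ and $w_{2g+1}+2<0$. So each dangling component is a smooth rational curve of degree $h-1$, meeting a non-dangling component at an $A_{2h+1}$ point.

At a point $x$ of type $A_{2h}$ or $A_{2h+1}$, let $Q_x$ be the quotient of $\omega_{X,x}$ by the forms with at most simple poles. It has basis $x^j\,dx/y$ for $0\le j<h$. The seminormalization of $X$ is connected, so the map

$$H^0(\omega_X)\to\bigoplus_xQ_x \tag{7.2}$$

is surjective. Thus $\omega_X$ is globally generated at the non-nodal singular points and along the dangling components.

We have $u_{\mathcal X}=a$ at all vertices, and $u_{\mathcal X}-a$ strictly decreases away from Γ. Hence the vertices off Γ are dangling. By (2.1), $u_{\mathcal X}=0$ over the nodes and smooth points of the other components. It follows that $u_{\mathcal X}=u_{\Lambda_*}$.

*For weights $c_i\ge0$, the right side of (2.2) is nonnegative.* Given a basis $s_i$, expand a nonzero maximal minor of (7.2). This yields distinct indices $i(x,j)$ with two properties. The sections $s_{i(x,j)}$ map to a basis of $Q_x$, and the $j$-th coefficient of $s_{i(x,j)}$ is nonzero. Put $S_x=\sum_jc_{i(x,j)}$.

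At an $A_{2h}$ point we have $f_b(2j)\le c_{i(x,j)}$ and $f_b(2h-1)=0$. On a non-dangling branch of an $A_{2h+1}$ point we have $f_b(j)\le c_{i(x,j)}$ and $f_b(h)=0$. Convexity gives, respectively,

$$2\int f_b\le\frac{(2h-1)^2}{h^2}S_x,\qquad 2\int f_b\le\frac{2h}{h+1}S_x .$$

It suffices to check these bounds on the functions $y\mapsto(r-y)_+$. They hold there because $r^2/\sum_{j\ge0}(r-ej)_+$ is nondecreasing in $r$ for $e=1,2$.

A dangling component contributes at most $\frac{2(h-1)}hS_x$, by Chow semistability of the rational normal curve. In each case, the inequality $w(x)\ge0$ says exactly that the sum of these bounds at $x$ is at most $tS_x$. Hence $\sum e_v\le t\sum c_i$.

*The lattice $\Lambda_*$ minimizes $F_t$.* Suppose it does not. For weights of arbitrary sign, let $\mu(c)$ be the initial slope of $F_t(\langle\pi^{\epsilon c_i}s_i\rangle)$. As the basis varies, only finitely many rational piecewise linear functions μ occur. They are nonnegative on $c\ge0$, and one of them takes a negative value.

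Let η be the maximum of $-\mu(c)$ over all bases and all $c$ with $\min c_i=-1$. It is finite, positive and attained at a rational point. By Lemma 2.1, $\Lambda_*$ minimizes $F_t+\eta\operatorname{pen}$. So does a nearby lattice $\Lambda'$ with $F_t(\Lambda')<F_t(\Lambda_*)$.

Every minimizer of this function is tight. It is also saturated: since $\Lambda_*$ is saturated, saturation changes neither $u_\Lambda$ nor pen. By Theorem 3.1, $\Lambda'=H^0(\omega_{\mathcal X'})$ for an A-model $\mathcal X'$ with $h_t(\mathcal X')<h_t(\mathcal X)$.

By elementary divisors, $\mathcal X$ and $\mathcal X'$ have framings $z$ and $\rho(\pi)z$ in $P(R)$, where ρ is a rational cocharacter of $G$. For rational $\epsilon\in[0,1]$, put $z_\epsilon=\rho(\pi^\epsilon)z$. The valuations of its weight coordinates are affine in ε, so $z_\epsilon\in\mathbb H(R)$.

Its lattice $\Lambda_m$ contains $H^0(\mathcal X_0,L^m)$, since this holds at both endpoints. So $u\ge0$. The function $k-t\ell$ is affine in ε, and pen is convex. Hence equality holds in Lemma 5.1, and $\Lambda_1$ again minimizes $F_t+\eta\operatorname{pen}$. By Theorem 3.1 and Lemma 5.1, each $z_\epsilon$ is a framed A-model.

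For small $\epsilon>0$, the special point of $z_\epsilon$ is $\lim_{\tau\to0}\rho(\tau)\bar z$. Thus a multiple of ρ defines a test configuration for $X$ in $\mathcal A$. Its weight is a positive multiple of $h_t(\mathcal X')-h_t(\mathcal X)<0$. This contradicts Lemma 7.1. ∎

## 8. Proof of Theorem C

By Theorem B, the possible non-nodal singularities and their values $\theta w(x)$ are as follows. All other types have $w(x)<0$.

| $A_2$ | $A_3$ | $A_4$ | dangling $A_5$ | $A_5$ | $A_6$ | dangling $A_7$ |
|---|---|---|---|---|---|---|
| $2\theta-1$ | $\theta-1$ | $3\theta-4$ | $2\theta-3$ | $\theta-3$ | $2\theta-9$ | $\theta-6$ |

### Reduction to chains

For fixed $(g,n)$, only finitely many functions of $t$ occur as weights of diagrams. So at a wall, some semistable curve has a diagram whose weight vanishes there without vanishing identically. The corresponding central fibre is semistable too.

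Group its moving components into *rosaries*, the maximal chains or cycles joined at non-nodal points. Each rosary carries its own $\mathbb G_m$-action, whose weight must vanish at the wall. For some rosary this weight is not identically zero.

That rosary is not a cycle. A cycle has an even number of points of types $A_3$ and $A_5$, so θ times its weight is constant.

For a chain, vanishing of (7.1) means that the non-dangling components can be given labels $S_1,\dots,S_r$ satisfying two rules:

- consecutive labels sum to $\theta-1$ or $\theta-3$, according as the components meet in an $A_3$ or an $A_5$ point;
- each end prescribes the adjacent label, which is $0$ at a node or marked point, and otherwise one of $2\theta-1$, $3\theta-4$, $2\theta-3$, $2\theta-9$, $\theta-6$.

Each $S_i/\theta$ is an alternating sum along the chain. This sum is the weight of a diagram, in which alternate singular points are the centres of links. Hence $S_i\ge0$.

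Conversely, take a chain with nonnegative labels. If it has marked ends, attach them nodally to a general pointed curve of genus at least three. Up to the replacement in Lemma 7.1, the links of the resulting curve are the invariant affine neighbourhoods of its non-nodal singularities. The weight of any diagram is $\theta^{-1}\sum a_iS_i$. Here $a_i$ is the number of points of $J$ on the $i$-th component minus the number of link centres on it, so $a_i\ge0$. The curve is therefore semistable.

Thus the walls are exactly the values of θ that admit a nonnegative labelling whose equations do not hold for all θ.

### Enumeration

If $r=1$, two different end values agree. This gives θ = 1/2, 4/3, 3/2, 9/2 or 6 when one of them is 0. Otherwise it gives at most θ = 1 or 3.

Let $r\ge2$. Then all labels lie in $[0,\theta-1]$.

If θ < 3, all joins are tacnodes and the end values lie in $\{0,3\theta-4,2\theta-3\}$. The two end values are equal or sum to $\theta-1$. With a nodal or marked end, the solutions are θ = 1, 4/3, 3/2, 2. Without one, there are two further solutions, 7/5 and 5/3. They are realized in genus five by a tacnode joining two $A_4$ ends or two dangling $A_5$ ends.

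If θ ≥ 3, the end values $S,S'$ lie in $\{0,\theta-6,2\theta-9\}$. They satisfy

$$S-S'\in2\mathbb Z\qquad\text{or}\qquad S+S'\in\theta+1+2\mathbb Z.$$

With no $A_6$ end, a nontrivial relation makes θ an integer. The value 4 is impossible, since both ends would be 0. An $A_6$ end requires $9/2\le\theta\le8$. With one such end, 2θ is an integer. With two, 3θ is an odd integer. Hence $\theta\in W_1\cup W_2$, and $W_2$ occurs only when the chain is the whole unmarked curve.

To realize the remaining values, note that an $A_5$ join followed by an $A_3$ join takes the label $S$ to $\theta-3-S$ and then to $S+2$. This step is allowed when $0\le S\le\theta-3$. Starting from 0, repeat it as follows.

- For odd θ ≥ 3, reach $\theta-3$, and return to 0 by an $A_5$ join.
- For even θ ≥ 6, reach $\theta-6$.
- For θ = 9/2, 11/2, 13/2, 15/2, reach $2\theta-9$.

For θ = 17/3, 19/3, 23/3, start at $2\theta-9$, pass to $8-\theta$ by a tacnode, and repeat the step until the label is $2\theta-9$ again.

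### The varieties change

Since κ is ample on $\overline M_{g,n}$, a nodal curve that is semistable at α is also semistable at α + ε. So $\overline{\mathcal M}_{g,n}(\alpha+\epsilon)$ has complement of codimension at least two in $\overline{\mathcal M}_{g,n}(\alpha)$.

Suppose the morphism of good moduli spaces were an isomorphism. Then a multiple of the log canonical divisor for α + ε would be pulled back from $\overline M_{g,n}(\alpha)$ on all of $\overline{\mathcal M}_{g,n}(\alpha)$. This is impossible, because the group $\mathbb G_m$ of the rosary acts nontrivially on its fibre. ∎
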